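# The Price of Anarchy of Network Creation at Polynomially Sublinear Link Prices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the network creation game in which each of $n$ players buys links at price $\alpha$ and pays the sum of her distances to all other players. At the price $\alpha=n^{1-\varepsilon}$, the known lower bound on the price of anarchy is linear in $1/\varepsilon$, while the known upper bound is of order $3^{1/\varepsilon}$. We show that the price of anarchy is $\Theta(2^{1/\varepsilon})$. The bounds hold with absolute constants for every large $n$, and $\varepsilon$ may tend to zero as fast as $(\log n)^{-1/6}$. The lower bound is attained by strict Nash equilibria, which we obtain by gluing randomly labelled copies of a finite geometry in a recursive pattern.

**Key Words:** network formation; price of anarchy; strict Nash equilibrium; generalized quadrangle.

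**JEL:** D85; C72.

## 1 Introduction

In many communication networks a link is paid for by one party and used by everyone. Each party compares the price of a link with the distances it saves her, and ignores the distances it saves others. Fabrikant et al. (2003) model this situation as a game. They measure the loss from decentralization by the *price of anarchy*, the ratio between the social cost of the worst equilibrium and that of the best network.

In this paper we ask how this loss depends on the price of a link. With $n$ players the natural unit of price is $n$, the value of moving one step closer to everybody. We therefore write the price as $\alpha=n^{1-\varepsilon}$. Demaine et al. (2012) show that the price of anarchy is $O(3^{1/\varepsilon})$. Alimi et al. (2026) show that its limit superior is at least $\lceil 1/\varepsilon\rceil-1$, and point out the exponential gap that remains.

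We close this gap. For all large $n$ and all $\varepsilon$ between $(\log n)^{-1/6}$ and $1/8$, *the price of anarchy lies between $2^{1/\varepsilon}/16$ and $16\cdot 2^{1/\varepsilon}$.*

The main work is the lower bound. We need a network with long distances in which no player wants another link, although links are cheap, and no player wants to drop or move a link. A recursive structure meets the first requirement: almost all pairs of players are at nearly the same distance, so a shortcut helps with very few destinations. To meet the second, we build this structure from cells in which each link is needed for its own set of destinations. These sets are drawn independently in different cells, so a player cannot find a substitute for her links elsewhere.

### 1.1 Related work

Fabrikant et al. (2003) prove an upper bound of $O(\sqrt\alpha)$, and Albers et al. (2006) give a constant bound for $\alpha=O(\sqrt n)$. Demaine et al. (2012) prove the bound $2^{O(\sqrt{\log n})}$ in general, and the bound $4.667\cdot3^{\lceil1/\varepsilon\rceil}+8$ for $\alpha<n^{1-\varepsilon}$. Our upper bound follows their method of growing balls, with an averaging argument that lowers the base from 3 to 2. For $\alpha>2n$ all equilibria are trees and the price of anarchy is constant (Dippel and Vetta, 2024).

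The closest work is Alimi et al. (2026), who disprove the conjecture that the price of anarchy is bounded by an absolute constant. Their equilibria are polarity quotients of flag graphs that nearly attain the Moore bound, and give a lower bound of order $\sqrt{\log n/\log\log n}$. We use two of their ideas: each link should have many private destinations, and no player should buy much more than half of her links. A network close to the Moore bound has at most logarithmic diameter, so we use such graphs only as cells.

Our recursive pattern is that of the Sierpiński graphs (Klavžar and Milutinović, 1997). Lavrov, Loh and Messegué (2019) use the related Hanoi graphs over a large alphabet to obtain distance-uniform graphs of large diameter. Schlegel (2026) turns their graphs into equilibria of the game in which a player pays her *maximum* distance, and notes that his construction does not give equilibria of the sum game.

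Section 2 presents the model. Section 3 gives the upper bound, the construction and the main result. Section 4 records comparative statics, Section 5 discusses the scope of the result, and Section 6 concludes. Proofs are in Appendix A.

## 2 Model

Players form links unilaterally, and a link can be used by anyone in either direction.

### 2.1 Setup

There are $n$ players. A strategy of player $u$ is a set $s_u$ of other players, to whom she buys links. A profile $s$ induces the undirected graph in which $u$ and $v$ are adjacent if $v\in s_u$ or $u\in s_v$. We write $N(u)$ for the set of neighbors of $u$, and $d$ for graph distance, which is infinite between components. The cost of $u$ is
$$c_u(s)=\alpha|s_u|+\sum_x d(u,x).$$
The social cost is $\sum_u c_u(s)$.

**Assumption 1.** *The price is $\alpha=n^{1-\varepsilon}$, where $(\log n)^{-1/6}\le\varepsilon\le 1/8$.*

Logarithms are to base 2. Asymptotic notation refers to $n\to\infty$ and is uniform in $\varepsilon$. For $\varepsilon>1/8$ the price of anarchy is bounded by an absolute constant (Demaine et al., 2012), so the upper limit on $\varepsilon$ loses nothing.

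### 2.2 Stable networks

**Definition 1.** *A profile is a Nash equilibrium if no player can lower her cost by changing her strategy. It is strict if every change raises her cost. The price of anarchy $\mathrm{PoA}(n,\alpha)$ is the largest social cost of a Nash equilibrium, divided by the smallest social cost of any profile.*

A deviation may drop and add any number of links at once.

## 3 Analysis

### 3.1 Preliminary considerations

Suppose that a ball around a player contains at most half of the population, and is not much larger than the smallest ball of half its radius. Then a link to a random member of the ball saves her a step to many destinations. In equilibrium, balls must therefore grow by a factor of about $n^\varepsilon$ whenever their radius doubles.

**Proposition 1.** *Under Assumption 1 and for large $n$, every Nash equilibrium has diameter less than $16\cdot2^{1/\varepsilon}$, and $\mathrm{PoA}(n,\alpha)\le16\cdot2^{1/\varepsilon}$.*

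### 3.2 The network

Put
$$k=\lfloor1/\varepsilon\rfloor-3\ge5,\qquad D_j=3\cdot2^j,\qquad R=D_k .$$
The construction has three further integer parameters: $q$, a power of 2 with odd exponent, and $r,m$ with
$$2q^{3/2}\le r\le40q^{3/2},\qquad 2r\le m\le3r.\tag{1}$$

**The cell.** Let $F$ be the polarity graph of the symplectic generalized quadrangle of order $q$, recalled in Appendix A. It has $\nu=(q+1)(q^2+1)$ vertices, degrees at most $q+1$, and diameter at most 3. We mark some of its vertices as *ports*.

**Lemma 1.** *For large $q$ there is a set $\Pi$ of $m$ ports in $F$ with the following properties.*

*(i) No two ports are adjacent, and each vertex is within distance 1 of at most 7 ports.*

*(ii) Each vertex is within distance 2 of at most $1.01\,m/q$ ports.*

*(iii) Let $T$ be a set of $t\ge1$ neighbors of a vertex $u$. Let $Y$ be a set of at most $\min\{1.2t,\,0.61q\}$ vertices outside $T\cup\{u\}$. Then at least $tm/(4q)$ ports are at distance 3 from every vertex of $(N(u)\setminus T)\cup Y$.*

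Fix such a set $\Pi$, and two ports $\pi_1,\pi_2$ at distance 3.

**Labels.** Take alphabets $\Sigma\subset\Sigma^+$ of sizes $r$ and $m$. For each *address* $w\in\Sigma^{k-1}\times\Sigma^+$ take a copy of $F$, called the *cell* $w$. Label its ports bijectively with the letters of $\Sigma^+$, subject to one rule:

> **(L)** The last letter $w_k$ labels $\pi_1$. The last letter of $w$ that differs from $w_k$, if there is one, labels $\pi_2$.

Subject to (L), the labellings are uniformly random and independent across cells. By "port $a$" of a cell we mean its port with label $a$.

**Gluing.** For a prefix $p$ of length $k-j$, the *block* $G_p$ of *height* $j$ consists of the cells whose address starts with $p$. Its *corner* $a$ is port $a$ of the cell $pa^j$, where $a^j$ is the letter $a$ repeated $j$ times. Here $a\in\Sigma$ if $j\ge1$, and $a\in\Sigma^+$ if $j=0$.

For every two sub-blocks $G_{pa},G_{pb}$ of a block $G_p$, identify corner $b$ of $G_{pa}$ with corner $a$ of $G_{pb}$. This gluing is optional if both $a$ and $b$ lie outside $\Sigma$, and compulsory otherwise. Each port is glued at most once. The vertices of the resulting graph $G$ are the players.

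The extra letters and the optional gluings serve only to reach the exact population size.

**Lemma 2.** *For large $n$ one can choose $q,r,m$ satisfying (1), and the optional gluings, so that $G$ has exactly $n$ vertices and*
$$r=\Omega(n^{\varepsilon+\varepsilon^2}),\qquad q=O(n^{8\varepsilon/9}),\qquad k^4=o(\log q).\tag{2}$$

We make these choices before drawing the labels.

**Buyers.** A link incident to a port is bought by its other endpoint. Orient the remaining edges of $F$ so that in-degree and out-degree differ by at most one at each vertex, and in every cell let tails buy. Thus ports buy nothing. Every other player lies in a single cell and buys at most $q/2+8$ links.

### 3.3 Stable networks

We need three properties of $G$. The first holds for every labelling.

**Lemma 3.** *The diameter of $G$ is at most $R$.*

A new link to $z$ can therefore shorten the route to $x$ only if $d(z,x)\le R-2$. There are few such destinations.

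**Lemma 4.** *With probability $1-o(1)$, every player has $O(n\log n/r)$ players within distance $R-2$.*

The third property says that dropped links cannot be replaced by a comparable number of new ones.

**Lemma 5.** *With probability $1-o(1)$ the following holds for all $u,T,S$. Suppose that $T$ is a set of $t\ge1$ players to whom $u$ buys links, and $S$ is a set of at most $1.2t$ players outside $T\cup\{u\}$. Then more than $t\alpha$ players other than $u$ are at distance $R$ from every member of $(N(u)\setminus T)\cup S$.*

A player who adds many more links than she drops pays more than she saves, by Lemma 4. Any other deviation costs her an extra step to too many destinations, by Lemma 5. This gives our main result.

**Proposition 2.** *There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and all $\varepsilon$ satisfying Assumption 1,*
$$\frac{2^{1/\varepsilon}}{16}\;\le\;\mathrm{PoA}(n,n^{1-\varepsilon})\;\le\;16\cdot2^{1/\varepsilon}.$$
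*The lower bound holds even for strict Nash equilibria.*

## 4 Comparative statics

Up to a bounded factor, the price of anarchy doubles each time $\log n/\log(n/\alpha)$ increases by one. Since Proposition 2 is uniform in $\varepsilon$, it applies directly to prices whose exponent changes with the population.

**Corollary 1.** *Let $\alpha_n=n^{1-\varepsilon_n}$ satisfy Assumption 1.*

1. *The price of anarchy stays bounded if and only if $\varepsilon_n$ stays bounded away from zero.*
2. *For $\varepsilon_n=(\log n)^{-1/6}$ the price of anarchy is $\Theta\big(2^{(\log n)^{1/6}}\big)$. It thus exceeds every power of $\log n$, although $\alpha_n=o(n)$.*

## 5 Discussion

Independent labels are central to our argument. If all cells were labelled alike, a neighbor would have copies in distant cells that serve the same typical destinations. Moving a link to such a copy would keep those destinations and also create a shortcut. Independent labels remove these substitutes, while rule (L) keeps the randomness from accumulating along long paths.

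The lower limit on $\varepsilon$ comes from a loss of $2^{O(k^4)}$ in the proof of Lemma 5, which we have not optimized. We do not determine the price of anarchy for prices above $n\,2^{-(\log n)^{5/6}}$.

## 6 Conclusion

At the link price $n^{1-\varepsilon}$, the price of anarchy of the sum network creation game has order $2^{1/\varepsilon}$, and restricting attention to strict equilibria does not change this order. It would be interesting to know whether the price of anarchy converges for fixed $\varepsilon$, and to what limit.

## Appendix A: Proofs

### Two standard tools

**Chernoff bounds.** Let $X$ be a sum of $[0,1]$-valued variables revealed one at a time, and let $0<\delta\le1$.

- If their conditional means have deterministic lower bounds summing to $\mu$, then $\Pr[X\le(1-\delta)\mu]\le e^{-\delta^2\mu/2}$.
- If they have deterministic upper bounds summing to $\mu$, then $\Pr[X\ge(1+\delta)\mu]\le e^{-\delta^2\mu/3}$.

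The same bounds hold for a hypergeometric variable with mean $\mu$ (Hoeffding, 1963).

**The graph $F$.** A generalized quadrangle of order $q$ has $\nu$ points and $\nu$ lines. Each line has $q+1$ points, each point is on $q+1$ lines, and two points share at most one line. A point off a line is collinear with exactly one point of that line.

When $q$ is a power of 2 with odd exponent, the symplectic quadrangle has a polarity: a bijection $y\mapsto y^*$ from points to lines such that $x\in y^*$ if and only if $y\in x^*$ (Tits, 1962; Payne and Thas, 2009). The graph $F$ joins distinct points $x,y$ when $x\in y^*$.

Let $v^\perp$ be the set of points collinear with $v$, including $v$. The axioms give $|v^\perp|=q^2+q+1$, and $|v^\perp\cap y^\perp|=q+1$ for $v\ne y$. The ball of radius 2 around $y$ in $F$ is $B(y)=y^\perp\cup y^*$. Every point is collinear with a point of $y^*$, so $F$ has diameter at most 3.

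### Proofs of claims from Sections 3.1 and 3.2

**Proof of Proposition 1.** Fix an equilibrium, and let $b(t)$ be the smallest size of a ball of radius $t$. Suppose the ball $U$ of radius $2t+2$ around $u$ has at most $n/2$ members.

For $x\notin U$, let $y$ be the vertex at distance $t+2$ from $u$ on a shortest path to $x$. Every $z$ within distance $t$ of $y$ lies in $U\setminus\{u\}$, and a link $uz$ would save at least one step to $x$. The savings of the links $uz$, $z\in U\setminus\{u\}$, therefore sum to at least $b(t)n/2$. Each is at most $\alpha$, so $|U|\ge b(t)n^\varepsilon/2$. Hence
$$b(2t+2)>n/2\qquad\text{or}\qquad b(2t+2)\ge b(t)\,n^\varepsilon/2 .$$

Iterate from $t=0$ for $j=\lceil1/\varepsilon\rceil+1$ steps. Since $(n^\varepsilon/2)^j\ge n$ for large $n$, we get $b(2^{j+1}-2)>n/2$. Any two balls of this radius meet. The diameter $\Delta$ is thus at most $2^{j+2}-4\le16\cdot2^{1/\varepsilon}-4$.

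Fix a shortest-path tree, and suppose $u$ buys $\tau_u$ of its links. She could keep only these and buy a link to the root, so $c_u\le\alpha(\tau_u+1)+(n-1)(\Delta+1)$. No link is bought twice in equilibrium, so the social cost is at most $\alpha(2n-1)+n(n-1)(\Delta+1)$. Every profile costs at least $\alpha(n-1)+n(n-1)$. The ratio is at most $\max\{3,\Delta+1\}$. ∎

**Proof of Lemma 1.** Choose $m$ points one at a time, each uniformly among those at distance at least 2 from all earlier choices. At most $m(q+2)=o(q^3)$ points are ever excluded. Each choice therefore falls in a given set $X$ with conditional probability at most $(1+o(1))|X|/q^3$.

A given vertex is within distance 1 of eight chosen points with probability $O(m^8q^{-16})=O(q^{-4})$. A union bound gives (i) with probability $1-o(1)$. Since $|B(y)|\le q^2+2q+2$ and $m/q\ge\sqrt q$, the Chernoff bound does the same for (ii).

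For (iii), define for each neighbor $v$ of $u$
$$A_v=v^\perp\setminus(u^*\cup u^\perp),\qquad\text{so that}\qquad |A_v|\ge q^2-q-1.$$
If $x\in A_v$, then $v$ is the only point of $u^*$ collinear with $x$. Also $x$ is adjacent to no neighbor of $u$, since $x\notin u^\perp$. So the sets $A_v$ are disjoint, and each point of $A_v$ is at distance 3 from all other neighbors of $u$.

Let $y\in Y$ and $v\in T$. The set $y^\perp$ contains at most $q+1$ points of $A_v$. The line $y^*$ contains at most one, unless $v\in y^*$. As $y\ne u$, this exception occurs for at most one $v\in T$. Hence $B(y)$ contains at most $t(q+2)+q$ points of $\bigcup_{v\in T}A_v$. The set
$$X=\bigcup_{v\in T}A_v\setminus\bigcup_{y\in Y}B(y)$$
therefore has at least $(0.39-o(1))tq^2$ points.

An earlier choice $y$ excludes at most two points of $v^\perp$, unless $v\in y^*$. As long as (i) has not been violated, at most $2m+7(q+2)=o(q^2)$ points of each $A_v$ are excluded. Each choice then falls in $X$ with probability at least $t/(3q)$.

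Apply the Chernoff bound, counting every step after a violation of (i) as a success. The probability that (i) holds and $|\Pi\cap X|<tm/(4q)$ is $e^{-\Omega(t\sqrt q)}$. There are $q^{O(t)}$ triples $(u,T,Y)$ for each $t$, so a union bound finishes the proof. ∎

**Proof of Lemma 2.** Put $r(q)=\lfloor(n/2\nu(q))^{1/k}\rfloor$. Let $q$ be the largest power of 2 with odd exponent such that $r(q)\ge2q^{3/2}$, and let $r=r(q)$. Maximality and $\nu(4q)\le64\nu(q)$ give $r\le17\cdot64^{1/5}q^{3/2}\le40q^{3/2}$.

Since $n<2\nu(r+1)^k$ and $\nu=O(r^2)$, we have $k=o(r)$. It follows that
$$2\nu r^k\le n\le2.1\nu r^k,\qquad r=\Theta(n^{1/(k+2)}).$$
The first two estimates in (2) now follow from $1/\varepsilon-2<k+2\le1/\varepsilon-1$ and $\varepsilon\le1/8$. The third holds because $\log q=\Omega((\log n)^{5/6})$ and $k^4\le(\log n)^{2/3}$.

Let $M(m)$ be the number of vertices when no optional gluing is made. Then
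$$M(2r)\le2\nu r^k\le n\le3r^k(\nu-1.5r)\le M(3r).$$
Raising $m$ by one adds at most $r^{k-1}\nu$ vertices. The least $m\ge2r$ with $M(m)\ge n$ thus has $M(m)-n\le r^{k-1}\nu$. There are $r^{k-1}\binom{m-r}{2}\ge r^{k-1}\nu$ optional gluings, and each removes one vertex. Make $M(m)-n$ of them. ∎

### Distances in the network

**Proof of Lemma 3.** We claim that inside a block $G_p$ of height $j$, every vertex is within distance $D_j$ of each corner $c\in\Sigma$. This holds for $j=0$. For $j\ge1$, walk to corner $c$ of the vertex's own sub-block, which belongs to $G_{pc}$, and then to corner $c$ of $G_{pc}$. Each part takes at most $D_{j-1}$ steps.

Any two blocks of height $k-1$ share a corner, so the diameter is at most $2D_{k-1}=R$. ∎

We turn to lower bounds. A block meets the rest of $G$ only at its corners. A *crossing* of a block is a path inside it between two distinct corners. Two vertices of a cell are *close* if their distance in that cell is at most 2. A shortest crossing of a cell has length 2 if its ends are close, and length 3 otherwise.

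**Lemma 6.** *Let $G_p$ have height $j\ge1$. A shortest crossing between its corners $a$ and $b$ has length $D_j-e$, where $e$ counts those of the two cells $pa^j,pb^j$ in which ports $a$ and $b$ are close.*

*Proof.* A crossing of a block crosses at least two sub-blocks. By induction, a crossing of a block of height $j$ has length at least $2^{j+1}$. One that consists of three or more crossings of sub-blocks therefore has length at least $3\cdot2^j=D_j$. The direct route through $G_{pa}$ and $G_{pb}$ has length at most $D_j$, so it is shortest.

By recursion, the length is the sum of the distances between ports $a$ and $b$ in the $2^j$ cells $p\sigma$, $\sigma\in\{a,b\}^j$. If $\sigma$ contains both letters, this distance is 3 by (L). ∎

A *site* is a pair $z=(w,y)$ of an address and a vertex of $F$. Each player corresponds to one or two sites, and we also write $z$ for the player. Each block of height $k-1$ has between $n/r$ and $2n/r$ sites.

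The *gates* of $z$ are the ports of cell $w$ within distance 1 of $y$. Let $L(z)$ consist of the letters of $w$ and the labels of the gates, so that $|L(z)|\le k+7$. If the player $z$ lies in a second cell, then the address of that cell and her label there use only letters of $L(z)$.

For $c\in\Sigma\setminus L(z)$, the *tests of $(z,c)$* are the following pairs of vertices.

- **Local tests.** In each cell containing the player $z$: the player $z$ and port $c$.
- **Transit tests.** In each cell with address $pac^j$, where $p$ is a possibly empty prefix of $w$, $a\in L(z)$ and $j\ge1$: port $c$ and port $b$, for each $b\in L(z)$.

There are $O(k^3)$ tests. A test *fails* if its two vertices are close. Let $h(z,c;K)$ be the number of cells of the block $K$ in which a test of $(z,c)$ fails.

**Lemma 7.** *Let $K$ be the block of height $j\le k-1$ that contains the site $z$, and let $c\in\Sigma\setminus L(z)$. Every path in $K$ from $z$ to corner $c$ has length at least $D_j-\min\{j+1,\,h(z,c;K)\}$.*

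*Proof.* We use induction on $j$. For $j=0$, port $c$ is not a gate. Its distance from $z$ is thus 3, or 2 if the local test fails.

Let $j\ge1$ and $K=G_p$, and let the site $z$ lie in $G_{pi}$. Note that $p$ is nonempty and $i\ne c$. Split the path into maximal segments that lie in one sub-block each. It consists of an initial segment in $G_{pi}$, possibly empty, followed by crossings of sub-blocks, the last of which is $G_{pc}$. If there are at least three crossings, the length is at least $3\cdot2^j=D_j$.

*One crossing.* The initial segment ends at corner $c$ of $G_{pi}$, and the induction hypothesis applies to it. The crossing joins corners $i$ and $c$ of $G_{pc}$. By Lemma 6 and (L), it is shorter than $D_{j-1}$ by at most one step, and only if ports $i,c$ are close in the cell $pc^j$. That is a failed transit test in a cell outside $G_{pi}$. The claim follows.

*Two crossings.* The path crosses some $G_{pl}$ with $l\notin\{i,c\}$, and then $G_{pc}$. Compared with $2D_{j-1}$, the two crossings can save one step in each of the following cells, and nowhere else:

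- (a) the cell $pc^j$, if ports $l,c$ are close;
- (b) the cell $pli^{j-1}$, if ports $i,c$ are close;
- (c) when $j\ge2$, the cell $plc^{j-1}$, if ports $i,c$ are close.

The total saving is at most $\min\{3,j+1\}$. The initial segment ends at corner $l$ of $G_{pi}$.

Suppose $l\notin L(z)$. If $j=1$, the initial segment has length at least 2. If $j\ge2$, it has length at least $D_{j-1}-j\ge4$ by induction. In both cases the path has length at least $D_j$.

Suppose $l\in L(z)$. Savings (a) and (c) are failed transit tests. Saving (b) is cancelled by the initial segment unless that segment is empty. In that case the player $z$ is port $i$ of the cell $pli^{j-1}$, and (b) is a failed local test. The cells involved are distinct, so the claim follows. ∎

Call a site $x=(w',y')$ *remote from $z$* if $L(x)\cap L(z)=\emptyset$ and $w'_2\ne w'_3$.

**Lemma 8.** *If $x$ is remote from $z$ and its address starts with $c$, then*
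$$d(z,x)\ge R-h(z,c;G)-\max_{l\in L(z)\cap\Sigma}h(x,l;G_c).$$

*Proof.* Write $D=D_{k-1}$, and let the address of $z$ start with $i$. A path from $z$ to $x$ consists of an initial segment in $G_i$, some crossings of blocks of height $k-1$, and a final segment in $G_c$.

The final segment starts at some corner $l$ of $G_c$. The cell $w'$ is not in $G_{cll}$, so this segment crosses $G_{cll}$. By Lemma 6 its length is at least $D_{k-3}-2\ge k+2$, since $k\ge5$.

If there are no intermediate crossings, apply Lemma 7 to $(z,c)$ and to $(x,i)$. If there are two or more, the length is at least $2(D-2)+k+2\ge R$.

Otherwise the path crosses one block $G_l$, between its corners $i$ and $c$. If $l\notin L(z)$, Lemma 7 gives length at least $(D-k)+(D-2)+(k+2)=R$. If $l\in L(z)$, the first two segments together have length at least $D-h(z,c;G)$, by the argument for savings (b) and (c) above. The final segment has length at least $D-h(x,l;G_c)$ by Lemma 7. ∎

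### Proofs of the remaining claims from Section 3.3

We reveal the labellings gradually. In a transit test of $(z,c)$, port $c$ sits at $\pi_1$. So once the positions of $z$ are known, each test asks whether one letter of one cell is close to a known vertex. A transit test whose letter is placed at $\pi_2$ by (L) passes surely. For the other tests, Lemma 1(ii) gives the following.

> **(F)** If at most $0.6m$ labels of a cell have been revealed, then an unrevealed letter is close to a given vertex with conditional probability at most $3/q$.

By (2), we have $2^{O(k^4)}=q^{o(1)}$ and $\log n=q^{o(1)}$.

**Proof of Lemma 4.** Fix a site $z$. Reveal the labels of its gates, and its position in its second cell if it has one. Then take the letters $c\in\Sigma\setminus L(z)$ in turn. At step $c$ reveal:

- the position of $c$ in the cells containing the player $z$;
- the labellings of the cells of the transit tests of $(z,c)$;
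- the labellings of all cells of $G_c$.

A cell of the second kind has an address that starts with a letter of $L(z)$, ends with $c$, and uses no other letter outside $L(z)$. Hence the cells of the second and third kinds are untouched before step $c$. In the cells containing $z$, at most $r+10\le0.6m$ labels are ever revealed.

Let $W_c$ be the fraction of sites $x$ of $G_c$ that are not remote from $z$, or for which the two subtracted terms in Lemma 8 sum to at least 2. It is determined at step $c$. To bound its conditional mean, take $x$ uniformly in $G_c$, and first reveal the labels of its gates and its possible second position in $G_c$.

The site $x$ fails to be remote with probability $O(k^2/r)$. If it is remote, consider the tests of $(z,c)$, together with the tests inside $G_c$ of the pairs $(x,l)$, $l\in L(z)\cap\Sigma$. There are $O(k^4)$ of them, and distinct tests concern distinct pairs of a cell and a letter. By (F), two of them fail with probability $O(k^8/q^2)=o(1/r)$.

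The conditional means of the $W_c$ thus sum to $O(k^2)=O(\log n)$. By the Chernoff bound, $\sum_cW_c=O(\log n)$ with probability at least $1-n^{-2}$.

By Lemma 8, each site within distance $R-2$ of $z$ is counted by some $W_c$, or lies in one of the at most $k+7$ blocks $G_c$ with $c\in L(z)$. Each block $G_c$ has at most $2n/r$ sites. A union bound over the at most $2n$ sites $z$ completes the proof. ∎

**Proof of Lemma 5.** Call the labelling of a cell *regular* if, for every triple $(u,T,Y)$ in Lemma 1(iii), at least $tm/(20q)$ of the ports described there carry letters of $\Sigma$. Apart from the two ports fixed by (L), this count is hypergeometric with mean at least $(1-o(1))tm/(12q)$. It is too small with probability $e^{-\Omega(t\sqrt q)}$. By a union bound, all cells are regular with probability $1-o(1)$.

Fix a site $u$ that is not a port, a set $T$, and a list of $s\le1.2t$ sites describing $S$. Let $Z$ consist of these $s$ sites and the sites of $N(u)\setminus T$ in the cell of $u$. Since $t\le q/2+8$, we have $s+7\le0.61q$ and $|Z|\le2q$.

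*Step 1: choosing letters.* Reveal the labelling of the cell of $u$, and suppose it is regular. For each $z\in Z$, reveal the labels of its gates and its possible second position. If $S$ turns out to meet $T\cup\{u\}$, there is nothing to prove.

Put $L=\bigcup_{z\in Z}L(z)$, so that $|L|=O(kq)$. The player $u$ keeps some neighbor, so $L$ contains the letters of her address. Every cell touched so far has an address made of letters of $L$.

Apply regularity with $Y$ the set of members of $S$ that lie in the cell of $u$. At least $tm/(20q)$ letters of $\Sigma$ label ports of this cell that are at distance 3, within the cell, from all members of $Z$ in it. None of these ports is a gate of a site in $N(u)\setminus T$. Hence at most $(s+1)(k+7)$ of these letters belong to $L$. Choose a set $C$ of $\lceil tm/(100q)\rceil$ of them outside $L$. Then $|C|\le m/150$.

*Step 2: one letter.* Take the letters $c\in C$ in turn. At step $c$ reveal the position of $c$ in each cell containing a member of $Z$. Reveal also the labellings of the cells of all transit tests of $(z,c)$, $z\in Z$, and of all cells of $G_c$. As in the proof of Lemma 4, the cells of these last two kinds are untouched before step $c$.

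If some test of some $(z,c)$ with $z\in Z$ fails, put $X_c=0$. Otherwise let $X_c$ be the fraction of sites $x$ of $G_c$ that are remote from all $z\in Z$ and satisfy $h(x,l;G_c)=0$ for all $l\in L\cap\Sigma$. By Lemmas 3 and 8, each site counted is at distance $R$ from every member of $Z$. None of them is $u$, since $c\notin L$.

We bound the conditional mean of $X_c$ in three parts.

1. *Local tests.* Those in the cell of $u$ pass by the choice of $C$. Any other cell contains some number $\lambda\le s+7\le0.61q$ of members of $Z$, because at most 7 neighbors of $u$ are ports. If $\lambda\ge1$, at least $0.99m$ of its labels are unrevealed, including $c$. By Lemma 1(ii), all its local tests pass with probability at least $1-1.03\lambda/q\ge e^{-2\lambda/q}$. The numbers $\lambda$ sum to at most $2s+7$. All local tests therefore pass with probability at least $e^{-3}$.

2. *Transit tests.* There are $O(k^3q)$ of them, and they involve at most $|L|=o(m)$ letters in any cell. By (F), all pass with probability at least $2^{-O(k^3)}$.

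3. *The destination.* Take $x$ uniformly in $G_c$, and reveal the labels of its gates and its possible second position in $G_c$. It is remote from all of $Z$ with probability $1-O(k|L|/r)=1-o(1)$. In that case the pairs $(x,l)$, $l\in L\cap\Sigma$, have $O(k^4q)$ tests inside $G_c$. Distinct tests concern distinct pairs of a cell and a letter, with $o(m)$ letters in any cell. By (F), all pass with probability at least $2^{-O(k^4)}$.

The three parts concern disjoint sets of cells. The conditional mean of $X_c$ is thus at least some $\mu=2^{-O(k^4)}=q^{-o(1)}$.

*Step 3: all deviations.* By the Chernoff bound, $\sum_{c\in C}X_c\ge\mu|C|/2$, except with probability at most $\exp(-tq^{1/2-o(1)})$. For each $t$ there are $n^{O(t)}$ choices of $u$, $T$ and the list of sites. Since $\log n=q^{o(1)}$, the inequality holds for all choices at once with probability $1-o(1)$.

Each block $G_c$ has at least $n/r$ sites, and each player has at most two. The number of players at distance $R$ from all of $Z$ is therefore at least
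$$\frac{\mu|C|\,n}{4r}\ \ge\ t\,n\,q^{-1-o(1)}\ >\ t\,n^{1-\varepsilon},$$
where the last step uses $q=O(n^{8\varepsilon/9})$. ∎

**Proof of Proposition 2.** The upper bound is Proposition 1. For the lower bound, fix labellings for which the conclusions of Lemmas 4 and 5 hold.

Let a player $u$ drop her links to a set $T$ of $t$ players and buy new links to a set $S$ of $s$ players, where $s+t\ge1$. A shortest path from $u$ does not return to $u$. Her new distance to $x\ne u$ is therefore at least
$$1+\min\{d(z,x):z\in(N(u)\setminus T)\cup S\},\tag{3}$$
where $d$ is distance in $G$.

Her distance to $x$ can fall only through some $z\in S$ with $d(z,x)\le R-2$, and it falls by at most $R$. By Lemma 4 and (2), her total saving is at most
$$s\cdot O(Rn\log n/r)=s\alpha\cdot O\big(2^kn^{-\varepsilon^2}\log n\big)\le s\alpha/10,$$
because $n^{\varepsilon^2}\ge2^{(\log n)^{2/3}}$ and $k\le(\log n)^{1/6}$.

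If $s>1.2t$, her spending on links rises by $(s-t)\alpha>s\alpha/6$, so her cost rises.

If $s\le1.2t$, then $t\ge1$. By Lemmas 3 and 5 and by (3), more than $t\alpha$ of her distances rise from at most $R$ to at least $R+1$. Her cost changes by more than
$$(s-t)\alpha+t\alpha-s\alpha/10\ \ge\ 0 .$$
Thus the profile is a strict Nash equilibrium.

By Lemma 4 its social cost is at least $(1-o(1))(R-1)n^2$. A star costs at most $\alpha n+2n^2=(2+o(1))n^2$. For large $n$ the ratio is at least $R/3=2^k\ge2^{1/\varepsilon}/16$. ∎
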